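\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
\def\Ga{\Gamma}
\def\HH{\mathcal H}
\def\KK{\mathcal K}
\def\LL{\mathcal L}
\def\A{\mathcal A}
\def\R{\mathcal R}
\def\OO{\mathcal O}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\nn{\mathfrak n}
\def\Hb{\overline{H}}

\begin{document}

\title[Higher reduced cohomology of polycyclic groups]{Higher reduced cohomology, polycyclic groups, and quasi-isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shalom and Sauer proved that quasi-isometric nilpotent groups have isomorphic real cohomology algebras. We extend this theorem to the groups $N\rtimes\ZZ^r$, where $N$ is finitely generated torsion-free nilpotent and $\ZZ^r$ acts semisimply. Up to finite index, these include all solvable arithmetic groups. The invariant is the real cohomology algebra when the eigenvalues of the action are positive, and a twisted form of it in general. The vanishing theorem behind the nilpotent case fails for these groups in degree $2$. We replace it by showing that a certain product of classes of degree $1$ annihilates the unwanted cohomology. We also prove that the reduced $\ell^p$-cohomology of an infinite polycyclic group vanishes in every degree, for $1<p<\infty$. This answers a question of Gromov for these groups, and our proof covers all elementary amenable groups of type $FP_\infty$.
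\end{abstract}
\maketitle

\section{Introduction}

Let $\Ga$ be a countable group acting by linear isometries on a Banach space $E$. An \emph{$n$-cochain} is an equivariant map $\Ga^{n+1}\to E$. We give the space $C^n(\Ga,E)$ of these maps the topology of pointwise convergence. The \emph{reduced cohomology} $\Hb^n(\Ga,E)$ is the quotient of the $n$-cocycles by the closure of the coboundaries.

When $E$ is a Hilbert space and $\Ga$ is finitely generated, the classes of degree $1$ are represented by harmonic cocycles. Bekka \cite{Bek} studied them as a module over the commutant of the representation and related them to irreducible affine isometric actions. For a polycyclic group they are accounted for by finite-dimensional representations, by theorems of Delorme \cite{Del} and Shalom \cite{Sha}; this is Shalom's property $H_{FD}$.

For a finitely generated nilpotent group much more holds: a unitary representation without invariant vectors has no reduced cohomology in any degree (\cite{Bla}, \cite{Sha}). Shalom deduced that the Betti numbers are quasi-isometry invariants among nilpotent groups, and Sauer \cite{Sau} did the same for the real cohomology algebra. See \cite{LN} for recent work on this higher vanishing property.

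This paper is about polycyclic groups in higher degrees. The first thing to note is that the analogue of $H_{FD}$ is false.

\begin{proposition}\label{Pro-Ex}
There exist a group $\Ga=\ZZ^3\rtimes\ZZ$ and an infinite-dimensional irreducible unitary representation $\HH$ of $\Ga$ with $\Hb^2(\Ga,\HH)\neq0$.
\end{proposition}

We show that the theorem of Shalom and Sauer extends nevertheless.

\begin{definition}
A \emph{standard} polycyclic group is a group $\Ga$ given with a finitely generated torsion-free nilpotent normal subgroup $N$ and an isomorphism $\Ga/N\cong\ZZ^r$, where $r\geq0$. It is \emph{split} if $\Ga=N\rtimes\ZZ^r$ and $\ZZ^r$ acts semisimply on the Lie algebra $\nn$ of the real Malcev completion of $N$.
\end{definition}

Every polycyclic group has a standard subgroup of finite index. Every solvable arithmetic group has a split one, since a connected solvable $\QQ$-group is the semidirect product of its unipotent radical and a torus.

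Let $\Ga$ be standard. Denote by $\Sigma$ the group generated by the unitary characters of $\ZZ^r$ which occur as composition factors of $H^*(N,\CC)$. Let $\R$ be the algebra of real-valued functions on $\ZZ^r$ which are linear combinations of elements of $\Sigma$, with $\Ga$ acting by translations. We set
$$B(\Ga)=H^*(\Ga,\R).$$
This is a finite-dimensional graded algebra. (Sums over characters of this kind appear in Kasuya's work \cite{Kas} on solvmanifolds.) If all eigenvalues of $\Ga$ on $\nn$ are positive, then $\Sigma$ is trivial and $B(\Ga)=H^*(\Ga,\RR)$. If $\Ga$ is split, we will see that
\begin{equation}\label{Eq-Split}
B(\Ga)\cong\Lambda(\RR^r)\otimes\{x\in H^*(N,\RR):\text{the $\ZZ^r$-orbit of $x$ is bounded}\},
\end{equation}
where $\Lambda$ denotes the exterior algebra.

\begin{theorem}\label{Theo1}
Let $\Ga$ and $\Ga'$ be quasi-isometric split polycyclic groups. Then the graded algebras $B(\Ga)$ and $B(\Ga')$ are isomorphic. In particular, if both groups have positive eigenvalues, then
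$$H^*(\Ga,\RR)\cong H^*(\Ga',\RR),$$
and $\Ga$ and $\Ga'$ have the same Betti numbers.
\end{theorem}

The case $r=r'=0$ is the theorem of Shalom and Sauer. The coefficients $\R$ are needed in general, as the example of $\ZZ^2\rtimes_{-1}\ZZ$ and $\ZZ^3$ shows.

\begin{remark}
(i) Finer classification results are known for special classes of polycyclic groups, notably lattices in Sol \cite{EFW} and in non-degenerate split abelian-by-abelian Lie groups \cite{Pen}. A recent preprint \cite{OAI} states that every finitely generated group quasi-isometric to a polycyclic group is virtually polycyclic. We use none of these results.

(ii) Theorem~\ref{Theo1} separates groups which asymptotic cones do not. Let $L$ be finitely generated torsion-free nilpotent, let $\rho:L\to GL_d(\ZZ)$ be unipotent, and set
$$\Ga_\rho=(\ZZ[\sqrt2]^d\rtimes_\rho L)\rtimes\ZZ,$$
where $\ZZ$ centralizes $L$ and multiplies $\ZZ[\sqrt2]^d$ by the powers of $3+2\sqrt2$. For given $L$ and $d$, these groups have bi-Lipschitz equivalent asymptotic cones \cite{Cor} and the same first Betti number. Formula \eqref{Eq-Split} gives $b_2(\Ga_\rho)=b_1(L)+b_2(L)+\beta(\rho)$, where $\beta(\rho)$ is the dimension of the space of $\rho$-invariant bilinear forms on $\RR^d$. So $\beta(\rho)$ is a quasi-isometry invariant in this family.
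\end{remark}

Theorem~\ref{Theo1} will follow from a statement about all standard groups. The coordinates of $\ZZ^r$ define classes $t_1,\dots,t_r\in H^1(\Ga,\RR)\subset B^1(\Ga)$. We put
$$\tau=t_1\cup\dots\cup t_r,$$
and we write $\Ann$ for the annihilator of an element of an algebra.

\begin{theorem}\label{Theo2}
Let $\Ga$ and $\Ga'$ be quasi-isometric standard polycyclic groups.

\noindent
(i) There is a linear isomorphism $x\mapsto\tilde x$ from $B^1(\Ga)$ to $B^1(\Ga')$ such that, for $\tilde\tau=\tilde t_1\cup\dots\cup\tilde t_r$, we have an isomorphism of graded algebras
$$B(\Ga)/\Ann(\tau)\cong B(\Ga')/\Ann(\tilde\tau).$$

\noindent
(ii) If $\Ga$ is split, then $\dim B^k(\Ga')\geq\dim B^k(\Ga)$ for every $k$.
\end{theorem}

The proof uses the transfer of cohomology along a measure coupling, which is due to Shalom and Sauer. There are two new steps. Multiplication by $\tau$ kills classes such as those of Proposition~\ref{Pro-Ex}, and this property of $\tau$ passes to the other side of the coupling.

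Our last result concerns the regular representation on $\ell^p(\Ga)$. Cheeger and Gromov \cite{CG} used the von Neumann dimension to prove that $\Hb^*(\Ga,\ell^2(\Ga))=0$ for every infinite amenable group. Gromov \cite[Chapter 8]{Gro} asked whether the same holds for all $1<p<\infty$. This is known for groups with infinite centre and suitable finiteness properties (\cite{Gro}, \cite{Kap}). For polycyclic groups, Tessera \cite{Tes} proved it in degree $1$; to our knowledge, the higher degrees were open.

\begin{theorem}\label{Theo3}
Let $\Ga$ be a finitely generated amenable group with a non-trivial torsion-free abelian normal subgroup of finite rank. Then
$$\Hb^n(\Ga,\ell^p(\Ga))=0\qquad\text{for all }n\geq0\text{ and }1<p<\infty.$$
\end{theorem}

\begin{corollary}\label{Cor1}
The same conclusion holds for every infinite group which is polycyclic, or elementary amenable of type $FP_\infty$, or a finitely generated amenable subgroup of $GL_d(\overline\QQ)$.
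\end{corollary}

\begin{remark}
We do not know whether Theorem~\ref{Theo1} holds for standard groups which are not split, and we do not settle Gromov's question for general amenable groups.
\end{remark}

\section{Reduced cohomology as a module over the cohomology algebra}

Hilbert spaces are real, except in Section~\ref{S:Ex}. We use the cup product
$$(a\cup c)(g_0,\dots,g_{k+n})=a(g_0,\dots,g_k)\,c(g_k,\dots,g_{k+n}).$$
A map $f$ acts on cochains by $(f^*c)(g_0,\dots,g_n)=c(fg_0,\dots,fg_n)$. For two maps $f$ and $f'$, the \emph{prism operator}
$$(hc)(g_0,\dots,g_{n-1})=\sum_{i=0}^{n-1}(-1)^i c(fg_0,\dots,fg_i,f'g_i,\dots,f'g_{n-1})$$
satisfies $dh+hd=f'^*-f^*$.

An orthogonal representation is \emph{weakly mixing} if it has no non-zero finite-dimensional subrepresentation. Its tensor product with any orthogonal representation then has no non-zero invariant vector. Every orthogonal representation is the Hilbert sum of a weakly mixing one and of finite-dimensional ones. A cocycle with values in a Hilbert sum is the limit of its finite partial sums, so $\Hb^n$ of the sum vanishes if it vanishes for each summand.

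Torsion-free polycyclic groups have finite classifying spaces. Their cohomology therefore commutes with algebraic direct sums, and it is finite-dimensional and reduced for finite-dimensional coefficients. We will use the two theorems quoted in the introduction in the following form.

\begin{proposition}\label{Pro-Known}
\textbf{(\cite{Bla}, \cite{Del}, \cite{Sha})}

\noindent
(i) If $N$ is finitely generated nilpotent and $\HH$ is an orthogonal representation with $\HH^N=0$, then $\Hb^n(N,\HH)=0$ for all $n$.

\noindent
(ii) If $\Ga$ is polycyclic and $\HH$ is weakly mixing, then $\Hb^1(\Ga,\HH)=0$.
\end{proposition}

The next lemma amounts to the continuity of the connecting map in the Wang sequence.

\begin{lemma}\label{Lem-Wang}
Let $t:\Ga\to\ZZ$ be a surjective homomorphism with kernel $L$, and let $\HH$ be an orthogonal representation of $\Ga$. If $x\in\Hb^n(\Ga,\HH)$ restricts to $0$ in $\Hb^n(L,\HH)$, then $t\cup x=0$ in $\Hb^{n+1}(\Ga,\HH)$.
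\end{lemma}

\begin{proof}
Choose $s\in\Ga$ with $t(s)=1$ and a cocycle $c$ representing $x$. Let $D^*$ be the complex of $L$-equivariant maps $\Ga^{*+1}\to\HH$, with pointwise convergence. The map $\rho(g)=gs^{-t(g)}$ is an $L$-equivariant retraction of $\Ga$ onto $L$. By the prism operator, $c-\rho^*(c|_L)$ is a coboundary in $D^*$. Hence $c$ is a limit of coboundaries in $D^*$.

Let $\theta$ be the indicator function of $\{t\geq0\}$, an $L$-invariant $0$-cochain. Let $s$ act on $D^*$ by $(sb)(g_0,\dots,g_m)=s\cdot b(s^{-1}g_0,\dots,s^{-1}g_m)$, and set
$$I(b)=\sum_{k\in\ZZ}s^k(d\theta\cup b)\qquad\text{for }b\in D^*.$$
At a given tuple, only the $k$ between $t(g_0)$ and $t(g_1)$ contribute. So $I$ is a continuous map $D^*\to C^{*+1}(\Ga,\HH)$, and $dI=-Id$. Therefore $I(c)$ is a limit of coboundaries. Since $sc=c$ and
$$\sum_{k\in\ZZ}d\theta(s^{-k}g_0,s^{-k}g_1)=t(g_1)-t(g_0),$$
the cocycle $I(c)$ represents $t\cup x$.
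\end{proof}

For the rest of this section, $\Ga$ is a standard polycyclic group. We call an orthogonal representation of $\Ga$ \emph{$\Sigma$-free} if its complexification contains no character belonging to $\Sigma$.

\begin{proposition}\label{Pro-Free}
Let $\HH$ be a $\Sigma$-free representation of $\Ga$.

\noindent
(i) If $\HH$ is finite-dimensional, then $H^*(\Ga,\HH)=0$.

\noindent
(ii) We have $\Hb^1(\Ga,\HH)=0$.

\noindent
(iii) We have $\tau\cup\Hb^n(\Ga,\HH)=0$ for every $n$.
\end{proposition}

\begin{proof}
(i) Proposition~\ref{Pro-Known}(i) gives $H^q(N,\HH)=H^q(N,\RR)\otimes\HH^N$. After complexification, the composition factors of this $\ZZ^r$-module are characters $\mu\chi$, where $\mu$ occurs in $H^q(N,\CC)$ and $\chi$ is a unitary character outside $\Sigma$. None of them is trivial. A non-trivial character of $\ZZ^r$ has no cohomology, so the $E_2$-term of the Hochschild--Serre spectral sequence vanishes.

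(ii) This follows from (i) and Proposition~\ref{Pro-Known}(ii).

(iii) We first show that every $x\in\Hb^n(\Ga,\HH)$ restricts to $0$ in $\Hb^n(N,\HH)$. The subspace $\HH^N$ and its orthogonal complement are $\Ga$-invariant, and Proposition~\ref{Pro-Known}(i) applies to the complement. So we may assume that $N$ acts trivially. The restriction to $N$ of a cocycle representing $x$ then defines a $\Ga$-equivariant element of
$$H^n(N,\HH)=\mathrm{Hom}(H_n(N,\RR),\HH).$$
Its image is a finite-dimensional orthogonal representation of $\ZZ^r$ and a quotient of $H_n(N,\RR)$. All characters in the image therefore belong to $\Sigma$, and the image is $0$.

Set $\Ga_i=\ker t_1\cap\dots\cap\ker t_i$, so that $\Ga_0=\Ga$ and $\Ga_r=N$. By Lemma~\ref{Lem-Wang} and downward induction on $i$, the class $t_{i+1}\cup\dots\cup t_r\cup x$ restricts to $0$ on $\Ga_i$. The case $i=0$ is the claim.
\end{proof}

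Let $C$ be the compact dual group of the discrete group $\Sigma$. The natural homomorphism $\Ga\to C$ has dense image, and it identifies $\R$ with the real trigonometric polynomials on $C$. By the argument for (i), only finitely many characters in $\Sigma$ have non-zero cohomology. Hence $B(\Ga)$ is finite-dimensional and
\begin{equation}\label{Eq-L2C}
B(\Ga)=\Hb^*(\Ga,L^2(C)).
\end{equation}

We denote by $W\subset B^1(\Ga)$ the span of $t_1,\dots,t_r$.

\begin{proposition}\label{Pro-Split}
Let $\Ga$ be split. Then $B(\Ga)=\Lambda(W)\otimes P$ for a subalgebra $P$ isomorphic to the algebra of classes in $H^*(N,\RR)$ with bounded orbit.
\end{proposition}

\begin{proof}
Let $\mathbf N$ be the real Malcev completion of $N$. The group $\Ga$ acts on $\mathbf N$ by affine maps and on $\RR^r$ by translations. The diagonal action on $\mathbf N\times\RR^r$ is free, proper and cocompact. Every $\ZZ^r$-invariant element of $\Lambda(\nn^*)\otimes\R$ defines an equivariant $\R$-valued differential form on this manifold. Since $\ZZ^r$ acts semisimply, taking invariants commutes with taking cohomology. We obtain an algebra homomorphism
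$$P:=(H^*(\nn)\otimes\R)^{\ZZ^r}\longrightarrow B(\Ga).$$
By Nomizu's isomorphism $H^*(\nn)\cong H^*(N,\RR)$ (see \cite{Nom}), restriction to $N$ identifies $P$ with the column $E_2^{0,*}$ of the Hochschild--Serre spectral sequence. By semisimplicity, $E_2=\Lambda(W)\otimes P$. This algebra is generated by permanent cycles. So the spectral sequence degenerates, and the multiplication map $\Lambda(W)\otimes P\to B(\Ga)$ is bijective.

Finally, evaluation of functions at $0\in\ZZ^r$ maps $P$ isomorphically onto the real part of the sum of the eigenspaces of $H^*(N,\CC)$ with unitary character. These are the classes with bounded orbit.
\end{proof}

\section{Proofs of the main results}

\subsection{Transfer of cohomology along a quasi-isometry}\label{SS:Transfer}

We recall the construction of Shalom \cite{Sha} and Sauer \cite{Sau} in the form we need. Let $\Ga$ and $\Ga'$ be quasi-isometric standard groups. Objects attached to $\Ga'$ carry a prime.

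By Gromov's criterion (\cite[0.2.C]{Gro}, \cite[\S2.1]{Sha}), there is a second countable locally compact space $\Omega_0$ with commuting, continuous, proper and cocompact actions of $\Ga$ and $\Ga'$. Set
$$\Omega=\Omega_0\times C\times C',$$
where $\Ga$ acts on $C$ by translations and trivially on $C'$, and symmetrically for $\Ga'$. Both actions are again proper and cocompact. They are free, as the groups are torsion-free. Choose relatively compact Borel fundamental domains $Y$ for $\Ga$ and $Y'$ for $\Ga'$.

By amenability, the compact space $\Ga'\backslash\Omega$ carries an ergodic $\Ga$-invariant probability measure. It lifts to an ergodic $\Ga\times\Ga'$-invariant Radon measure on $\Omega$, which induces a finite ergodic $\Ga'$-invariant measure on $\Ga\backslash\Omega$. Put
$$\LL=L^2(\Ga'\backslash\Omega)\qquad\text{and}\qquad\LL'=L^2(\Ga\backslash\Omega).$$
The projection $\Ga'\backslash\Omega\to C$ is $\Ga$-equivariant, so the image measure is the Haar measure and $L^2(C)\subset\LL$. Eigenvalues of an ergodic action are simple. Hence \emph{the orthogonal complement of $L^2(C)$ in $\LL$ is $\Sigma$-free}. Likewise, the complement of $L^2(C')$ in $\LL'$ is $\Sigma'$-free.

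Let $\KK$ be a separable orthogonal representation of $\Ga'$. Denote by $I\KK$ the Hilbert space of $\Ga'$-equivariant maps $\Omega\to\KK$ which are square-integrable on $Y'$. It is an orthogonal representation of $\Ga$, and $I\RR=\LL$. We regard elements $c$ of $C^n(\Ga,I\KK)$ and $c'$ of $C^n(\Ga',\LL'\otimes\KK)$ as $\KK$-valued maps on $\Omega\times\Ga^{n+1}$ and $\Omega\times\Ga'^{n+1}$. They are locally square-integrable in $\omega\in\Omega$ and satisfy
\begin{align*}
c(\gamma\gamma'\omega;\gamma g_0,\dots,\gamma g_n)&=\gamma'c(\omega;g_0,\dots,g_n),\\
c'(\gamma\gamma'\omega;\gamma'g'_0,\dots,\gamma'g'_n)&=\gamma'c'(\omega;g'_0,\dots,g'_n)
\end{align*}
for $\gamma\in\Ga$ and $\gamma'\in\Ga'$. In both cases, convergence means local $L^2$-convergence for each tuple.

For $\omega\in\Omega$, define $\varphi_\omega:\Ga'\to\Ga$ and $\psi_\omega:\Ga\to\Ga'$ by
$$g'^{-1}\omega\in\varphi_\omega(g')Y\qquad\text{and}\qquad g^{-1}\omega\in\psi_\omega(g)Y'.$$
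Then $\varphi_{\gamma\gamma'\omega}(\gamma'g')=\gamma\varphi_\omega(g')$. By properness, $\varphi_\omega(g')$ takes finitely many values when $g'$ is fixed and $\omega$ stays in a compact set. The analogous statements hold for $\psi$. So the formulas
$$(Tc)(\omega;\cdot)=\varphi_\omega^*c(\omega;\cdot)\qquad\text{and}\qquad(Sc')(\omega;\cdot)=\psi_\omega^*c'(\omega;\cdot)$$
define continuous chain maps. For the same reasons, the prism operators for $\varphi_\omega\psi_\omega$ and $\psi_\omega\varphi_\omega$ define homotopies from $ST$ and $TS$ to the identity. Thus $T$ induces an isomorphism
\begin{equation}\label{Eq-T}
T:\Hb^*(\Ga,I\KK)\longrightarrow\Hb^*(\Ga',\LL'\otimes\KK).
\end{equation}
If $a$ is a cochain with values in $L^\infty(\Ga'\backslash\Omega)$, then $Ta$ has values in $L^\infty(\Ga\backslash\Omega)$, and $T(a\cup c)=Ta\cup Tc$.

\subsection{Proof of Theorem~\ref{Theo2}}\label{SS:Theo2}

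(i) Let $\A\subset\Hb^*(\Ga',\LL')$ be the space of classes represented by cocycles with values in $L^\infty(\Ga\backslash\Omega)$. The cup product with such a cocycle, on either side, is continuous on $C^*(\Ga',\LL')$ and preserves coboundaries. Hence $\A$ is a graded-commutative algebra. By \eqref{Eq-L2C} and \eqref{Eq-T}, it contains the subalgebras
$$B=T(B(\Ga))\cong B(\Ga)\qquad\text{and}\qquad B'=B(\Ga').$$

Apply Proposition~\ref{Pro-Free}(ii) to the complements of $L^2(C)$ and $L^2(C')$. We get $B^1=\A^1=B'^1$, which defines the isomorphism $x\mapsto\tilde x=Tx$. In particular, $\tilde\tau=T\tau$ lies in both $B$ and $B'$. By Proposition~\ref{Pro-Free}(iii), applied to the complement of $L^2(C)$ in $\LL$, we have
$$\tilde\tau\A=\tilde\tau B.$$

We claim that $\tilde\tau\A=\tilde\tau B'$ as well. Let $\KK$ be the weakly mixing part of $\LL'$. By Proposition~\ref{Pro-Free}(i),
$$\Hb^*(\Ga',\LL')=B'\oplus\Hb^*(\Ga',\KK).$$
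Since $\tilde\tau\in B'$, we can represent $\tilde\tau$ by a cocycle $a$ with values in a finite-dimensional invariant subspace $F$ of $\R'$. It suffices to show that $a\cup c$ vanishes in $\Hb^*(\Ga',\LL')$ for every cocycle $c$ with values in $\KK$.

The representation $I\KK$ of $\Ga$ is $\Sigma$-free. Indeed, suppose its complexification had an eigenvector for a character in $\Sigma$. Dividing by the corresponding character of $C$, viewed as a function on $\Omega$, we would obtain a non-zero map which is $\Ga$-invariant and $\Ga'$-equivariant. This would be an invariant vector in the complexification of $\LL'\otimes\KK$, contradicting weak mixing.

By Proposition~\ref{Pro-Free}(iii), $\tau$ annihilates $\Hb^*(\Ga,I\KK)$. Let $a_0$ be a real-valued cocycle representing $\tau$. By \eqref{Eq-T}, the cup product with $Ta_0$ annihilates $\Hb^*(\Ga',\LL'\otimes\KK)$. Now
$$b\mapsto b\cup(1\otimes c)$$
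is a continuous chain map from $C^*(\Ga',\LL')$ to $C^*(\Ga',\LL'\otimes\KK)$, and $a$ and $Ta_0$ have the same reduced class. So $a\cup(1\otimes c)$ is a limit of coboundaries with values in $\LL'\otimes\KK$.

This cocycle has values in $F\otimes\KK$. Projecting orthogonally, we see that it is a limit of coboundaries with values in $F\otimes\KK$. The multiplication of functions $F\otimes\KK\to\LL'$ is equivariant. It is bounded, because $F$ is a finite-dimensional space of bounded functions. It sends $a\cup(1\otimes c)$ to $a\cup c$, and the claim follows.

Consequently, both $B$ and $B'$ map onto $\A/\Ann(\tilde\tau)$. The kernels are the annihilators of $\tilde\tau$ in $B$ and in $B'$. This proves (i).

\medskip
(ii) Let $\Ga$ be split, and write $B(\Ga)=\Lambda(W)\otimes P$ as in Proposition~\ref{Pro-Split}. Then $B(\Ga)/\Ann(\tau)\cong P$, so $B'/\Ann(\tilde\tau)\cong P$ by (i). Choose homogeneous elements $x_1,\dots,x_m$ of $B'$ projecting to a basis of this quotient. For $J\subset\{1,\dots,r\}$, let $\tilde t_J$ be the ordered product of the $\tilde t_j$ with $j\in J$.

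The elements $\tilde t_Jx_i$ are linearly independent. Indeed, given a non-trivial relation, choose $J$ minimal among the sets which occur in it, and multiply by the $\tilde t_j$ with $j\notin J$. The result is a non-trivial relation between the $\tilde\tau x_i$, which is impossible. So $B'$ contains a graded subspace isomorphic to $\Lambda(W)\otimes P=B(\Ga)$. \hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{Theo1}}

We need an elementary fact about finite-dimensional graded-commutative algebras whose part of degree $0$ is $\RR$. Exterior algebras are always generated in degree $1$.

\begin{lemma}\label{Lem-Alg}
Let $D=\Lambda(E)\otimes D_0$ be such an algebra and $U$ a subspace of $D^1$. Then $D/UD\cong\Lambda(E_1)\otimes(D_0/J)$ for some vector space $E_1$ and some graded ideal $J$ of $D_0$.
\end{lemma}

\begin{proof}
Write $U=(U\cap D_0^1)\oplus U_1$, and choose $E_1$ with $D^1=D_0^1\oplus U_1\oplus E_1$. The multiplication map $\Lambda(U_1\oplus E_1)\otimes D_0\to D$ is onto, since its image contains $E$ and $D_0$. By a dimension count it is an isomorphism. Take $J=(U\cap D_0^1)D_0$.
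\end{proof}

Let $\Ga$ and $\Ga'$ be split and quasi-isometric, and set $B=B(\Ga)$ and $B'=B(\Ga')$. Theorem~\ref{Theo2}(ii), applied in both directions, gives $\dim B=\dim B'$. So the elements $\tilde t_Jx_i$ of Subsection~\ref{SS:Theo2} form a basis of $B'$. It follows that $\Ann(\tilde\tau)=\widetilde WB'$, where $\widetilde W$ is the span of the $\tilde t_j$. Therefore
\begin{equation}\label{Eq-Exch}
B\cong\Lambda(W)\otimes(B'/\widetilde WB').
\end{equation}

Choose decompositions $B\cong\Lambda(E)\otimes B_0$ and $B'\cong\Lambda(E')\otimes B'_0$ in which $\dim B_0$ and $\dim B'_0$ are as small as possible. By \eqref{Eq-Exch} and Lemma~\ref{Lem-Alg},
$$B\cong\Lambda(E'')\otimes(B'_0/J)$$
for some $E''$ and $J$. By minimality,
$$\dim B_0\leq\dim(B'_0/J)\leq\dim B'_0.$$
Exchanging the roles of $\Ga$ and $\Ga'$ gives $\dim B_0'\leq\dim B_0$. Hence $J=0$. As $\dim B=\dim B'$, we have $\dim E''=\dim E'$, and so $B\cong B'$. \hfill$\blacksquare$

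\subsection{A criterion for the vanishing of reduced $\ell^p$-cohomology}

Let $\Ga$ be a finitely generated group with a left-invariant word metric, and let $1<p<\infty$. Let $\Delta_R\subset\Ga^{n+1}$ be the set of tuples of diameter at most $R$. Evaluation at the identity identifies $C^n(\Ga,\ell^p(\Ga))$ with the space of functions $c:\Ga^{n+1}\to\RR$ for which all the seminorms $\|c\|_R=\|c\|_{\ell^p(\Delta_R)}$ are finite. These seminorms define the topology.

A quasi-isometry $f$ induces a chain map with $\|f^*c\|_R\leq M\|c\|_{R'}$, where $M$ and $R'$ depend on $f$ only through its quasi-isometry constants. If two quasi-isometries are at bounded distance from each other, their prism operator is continuous, so the two chain maps are homotopic. In particular, we have the well-known fact that $\Hb^*(\Ga,\ell^p(\Ga))$ is a quasi-isometry invariant.

Gromov's argument for groups with infinite centre uses translations which move every point by a bounded amount. We use several commuting translations, each of which does so on only a part of the group.

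\begin{proposition}\label{Pro-Crit}
Let $\Ga$ be a finitely generated cocompact lattice in a second countable locally compact group $G$. Let $V_1\times\dots\times V_m$ be a closed abelian subgroup of $G$, with $m\geq1$ and each $V_j$ non-compact. Assume that there are homomorphisms $\lambda_j:\Ga\to\RR$ with $\sum_j\lambda_j=0$ such that the set
$$\{g^{-1}ag:\ g\in\Ga,\ \lambda_j(g)\geq-M\}$$
is relatively compact for all $j$, all $a\in V_j$ and all $M>0$. Then $\Hb^*(\Ga,\ell^p(\Ga))=0$.
\end{proposition}

\begin{proof}
Write $G=\bigsqcup_{\gamma\in\Ga}\gamma D$ with $D$ relatively compact and $e\in D$. Define $\rho:G\to\Ga$ by $x\in\rho(x)D$. For $a\in G$, set $f_a(g)=\rho(ag)$. We have
$$f_a(g)^{-1}f_a(g')\in Dg^{-1}g'D^{-1}\qquad\text{for all }g,g'\in\Ga,$$
and $f_{a^{-1}}$ is a coarse inverse of $f_a$. So the maps $f_a$ are quasi-isometries of $\Ga$ with constants independent of $a$, and $f_e$ is the identity.

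Let $c$ be an $n$-cocycle, and let $Z$ be the closure of the $n$-coboundaries. Choose $a_j\in V_j$, and write $a_I=\prod_{j\in I}a_j$ for $I\subset\{1,\dots,m\}$. We claim that
\begin{equation}\label{Eq-Alt}
\sum_I(-1)^{|I|}f_{a_I}^*c\in Z.
\end{equation}

Fix $R>0$, and let $E_j$ be the closed $R$-neighbourhood of $\{\lambda_j\geq0\}$ in $\Ga$. Then $\lambda_j$ is bounded below on $E_j$. Since $\sum_j\lambda_j=0$, every tuple in $\Delta_R$ has all its entries in one of the sets $E_j$. Put
$$J(g)=\{j:g\in E_j\}\qquad\text{and}\qquad F_I(g)=\rho(a_{I\cup J(g)}\,g).$$
The identity
$$a_{I\cup J(g)}\,g=a_Ig\prod_{j\in J(g)\setminus I}g^{-1}a_jg$$
shows that $F_I$ is at bounded distance from $f_{a_I}$. So the sum in \eqref{Eq-Alt} differs by a coboundary from $\sum_I(-1)^{|I|}F_I^*c$.

For $j\notin I$, the maps $F_I$ and $F_{I\cup\{j\}}$ agree on $E_j$. Hence, on a tuple with entries in $E_j$, the terms of the last sum cancel in pairs. That sum therefore vanishes on $\Delta_R$. Since $R$ is arbitrary, \eqref{Eq-Alt} follows.

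Now let each $a_j$ run through a sequence tending to infinity in $V_j$. For $I\neq\emptyset$, the element $a_I$ tends to infinity in $G$. So $f_{a_I}^*c$ tends to $0$ pointwise, while remaining bounded for every seminorm. As $1<p<\infty$, it tends weakly to $0$. The closed subspace $Z$ is weakly closed, and \eqref{Eq-Alt} gives $c\in Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{Theo3}}

Let $A_0$ be the given normal subgroup. By the Tits alternative \cite{Tit}, the image of $\Ga$ in $GL(A_0\otimes\QQ)$ is virtually solvable. By quasi-isometry invariance, we may replace $\Ga$ by a subgroup of finite index containing $A_0$. By the Lie--Kolchin theorem, we may thus assume that $[\Ga,\Ga]$ acts unipotently on $A_0\otimes\QQ$.

Choose a simple $\QQ[\Ga]$-submodule of the non-zero space of $[\Ga,\Ga]$-fixed vectors. The algebra $\QQ[\Ga]$ acts on it through a number field $K$, and $\Ga$ acts through a homomorphism $\chi:\Ga\to K^*$. The submodule has the form $Ka$ with $a\in A_0$. Let $A$ be the normal closure of $a$ in $\Ga$. We identify $A$ with the subring $\ZZ[\chi(\Ga)]$ of $K$.

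Let $S$ consist of the archimedean places of $K$ and of the finitely many other places $v$ for which $|\chi|_v$ is non-trivial. The ring $\OO_S$ of $S$-integers is the integral closure of $A$ in $K$. It is a finitely generated ring, hence a finitely generated $A$-module. Since $K=\QQ A$, some positive integer multiplies $\OO_S$ into $A$, so $A$ has finite index in $\OO_S$. Therefore $A$ is a cocompact lattice in $K_S=\prod_{v\in S}K_v$.

Form the locally compact group
$$G=(K_S\rtimes_\chi\Ga)/\{(-x,x):x\in A\},$$
with $\Ga$ discrete. It contains $\Ga$, and it contains $K_S$ as an open subgroup. We have $G=\Ga K_S$ and $\Ga\cap K_S=A$, so $\Ga$ is a cocompact lattice in $G$.

For $v\in S$, take $V_v=K_v$ and $\lambda_v=\log|\chi|_v$, with normalized absolute values. The product formula gives $\sum_{v\in S}\lambda_v=0$. For $x\in K_v$ we have $g^{-1}xg=\chi(g)^{-1}x$, which stays bounded when $\lambda_v(g)$ is bounded below. So Proposition~\ref{Pro-Crit} applies. \hfill$\blacksquare$

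\subsection{Proof of Corollary~\ref{Cor1}}

Each of these groups is finitely generated and has a subgroup of finite index which is torsion-free and solvable of finite Hirsch length. This is classical for polycyclic groups. For elementary amenable groups of type $FP_\infty$, it is a theorem of Kropholler; see \cite{KMN}. For the linear groups, it follows from the Tits alternative, the Lie--Kolchin theorem and Selberg's lemma. The last non-trivial term of the derived series of this subgroup satisfies the hypothesis of Theorem~\ref{Theo3}, and we conclude by quasi-isometry invariance. \hfill$\blacksquare$

\section{An explicit class in degree two}\label{S:Ex}

We prove Proposition~\ref{Pro-Ex}. Let $M\in SL_3(\ZZ)$ be the companion matrix of $X^3-5X^2+6X-1$, and let $\Ga=\ZZ^3\rtimes_M\ZZ$. The polynomial has one root in each of the intervals $(0,1)$, $(1,2)$ and $(2,4)$. We write the roots as $e^{-\mu_j}$, so that $\mu_1>0>\mu_2,\mu_3$ and $\mu_1+\mu_2+\mu_3=0$.

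Let $x_1,x_2,x_3$ be linear coordinates on $\RR^3$ diagonalizing $M$. The group $\Ga$ acts freely, properly and cocompactly on $\RR^3\times\RR$, the generator of $\ZZ$ acting by $(x,t)\mapsto(Mx,t+1)$. It preserves the metric
$$dt^2+\sum_je^{2\mu_jt}dx_j^2.$$

Consider the character $\chi=e^{ix_1}$ of $\ZZ^3$. The subgroup $x_1(\ZZ^3)$ of $\RR$ is stable under multiplication by $e^{-\mu_1}$, hence dense. So the conjugates of $\chi$ under $\ZZ$ are pairwise distinct. By Mackey's criterion, the infinite-dimensional representation $\HH=\Ind_{\ZZ^3}^\Ga\chi$ is irreducible.

By the $L^2$ de Rham theorem, $\Hb^*(\Ga,\HH)$ is the reduced $L^2$-cohomology of the complete manifold $(\RR^3/\ZZ^3)\times\RR$ with coefficients in the flat line bundle defined by $\chi$. Let $u$ be a smooth function of $t$, equal to $0$ for $t\leq0$ and to $1$ for $t\geq1$. The closed forms
$$\alpha=d(u\,e^{ix_1}dx_2)\qquad\text{and}\qquad\beta=d(u\,e^{-ix_1}dx_3)$$
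have coefficients in this line bundle and in its dual. They vanish for $t\leq0$. For $t\geq1$, their pointwise norms are $e^{\mu_3t}$ and $e^{\mu_2t}$. The volume element is $dt\,dx_1dx_2dx_3$, so both forms are square-integrable. We have
$$\alpha\wedge\beta=2i\,uu'\,dt\wedge dx_1\wedge dx_2\wedge dx_3,$$
and the integral of this form is non-zero. On a complete manifold, a closed $L^2$-form pairs to $0$ with every $L^2$-limit of differentials of $L^2$-forms. Hence the class of $\alpha$ in $\Hb^2(\Ga,\HH)$ is non-zero. \hfill$\blacksquare$

\begin{thebibliography}{KMN}

\bibitem[Bek]{Bek} B. Bekka, Harmonic cocycles, von Neumann algebras, and irreducible affine isometric actions, arXiv preprint, December 2016.

\bibitem[Bla]{Bla} P. Blanc, Sur la cohomologie continue des groupes localement compacts, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979).

\bibitem[CG]{CG} J. Cheeger and M. Gromov, $L_2$-cohomology and group cohomology, Topology \textbf{25} (1986).

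\bibitem[Cor]{Cor} Y. Cornulier, Asymptotic cones of Lie groups and cone equivalences, Illinois J. Math. \textbf{55} (2011).

\bibitem[Del]{Del} P. Delorme, 1-cohomologie des repr\'esentations unitaires des groupes de Lie semi-simples et r\'esolubles. Produits tensoriels continus de repr\'esentations, Bull. Soc. Math. France \textbf{105} (1977).

\bibitem[EFW]{EFW} A. Eskin, D. Fisher and K. Whyte, Coarse differentiation of quasi-isometries II: Rigidity for Sol and lamplighter groups, Ann. of Math. \textbf{177} (2013).

\bibitem[Gro]{Gro} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. \textbf{182}, 1993.

\bibitem[Kap]{Kap} E. Kappos, $\ell^p$-cohomology for groups of type $FP_n$, arXiv preprint, 2005.

\bibitem[Kas]{Kas} H. Kasuya, Minimal models, formality, and hard Lefschetz properties of solvmanifolds with local systems, J. Differential Geom. \textbf{93} (2013).

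\bibitem[KMN]{KMN} P. Kropholler, C. Mart\'{\i}nez-P\'erez and B. Nucinkis, Cohomological finiteness conditions for elementary amenable groups, J. Reine Angew. Math. \textbf{637} (2009).

\bibitem[LN]{LN} A. L\'opez Neumann and P. W. Nowak, Cocycles and positive functionals in higher cohomology, arXiv:2603.21431.

\bibitem[Nom]{Nom} K. Nomizu, On the cohomology of compact homogeneous spaces of nilpotent Lie groups, Ann. of Math. \textbf{59} (1954).

\bibitem[OAI]{OAI} OpenAI, Quasi-isometric recognition of virtually polycyclic groups, preprint, September 2026, github.com/openai/math.

\bibitem[Pen]{Pen} I. Peng, Coarse differentiation and quasi-isometries of a class of solvable Lie groups I, II, Geom. Topol. \textbf{15} (2011).

\bibitem[Sau]{Sau} R. Sauer, Homological invariants and quasi-isometry, Geom. Funct. Anal. \textbf{16} (2006).

\bibitem[Sha]{Sha} Y. Shalom, Harmonic analysis, cohomology, and the large-scale geometry of amenable groups, Acta Math. \textbf{192} (2004).

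\bibitem[Tes]{Tes} R. Tessera, Vanishing of the first reduced cohomology with values in an $L^p$-representation, Ann. Inst. Fourier \textbf{59} (2009).

\bibitem[Tit]{Tit} J. Tits, Free subgroups in linear groups, J. Algebra \textbf{20} (1972).

\end{thebibliography}

\end{document}
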